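# Planar graphs have polynomial slope number and polynomial angular resolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar graph of maximum degree $d$ has a crossing-free straight-line drawing with $d^{O(1)}$ slopes and angular resolution $d^{-O(1)}$. The best previous bounds were exponential in $d$. They are due to Keszegh, Pach and Pálvölgyi for slopes, and to Malitz and Papakostas for angles.

## 1. Introduction

All drawings in this paper are straight-line and crossing-free. The *angular resolution* of a drawing is the smallest angle between two edges with a common endpoint. The *planar slope number* of a graph is the least number of edge slopes in a drawing of it.

Malitz and Papakostas [11] used circle packings to show that planar graphs of maximum degree $d$ have drawings with angular resolution $\Omega(7^{-d})$. In the other direction, Garg and Tamassia [6] constructed graphs that force an angle $O(\sqrt{\log d}/d^{3/2})$. Miyata [12] reduced the power of the logarithm, and records that the exponential lower bound had not been improved.

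Answering a question of Dujmović, Eppstein, Suderman and Wood [4], Keszegh, Pach and Pálvölgyi [8] proved that the planar slope number is $2^{O(d)}$, and that it can be at least $3d-6$. Whether a polynomial bound holds has remained open; see [10], and [1] for a recent account. Polynomial bounds were known for special classes, including outerplanar graphs [9], planar partial 3-trees [7] and nested pseudotrees [2].

We prove polynomial bounds for both problems.

**Theorem 1.** *There is an absolute constant $C$ such that, for $d\ge2$, every plane graph of maximum degree at most $d$ has a drawing with the given embedding in which:*

1. *every edge is parallel to a nonzero integer vector of length at most $d^C$;*
2. *any two edges with a common endpoint form an angle of at least $d^{-C}$;*
3. *any two edges with a common endpoint have length ratio at most $d^C$.*

Thus the worst-case planar slope number is $d^{\Theta(1)}$, and the worst-case angular resolution is $d^{-\Theta(1)}$. One set of slopes serves all graphs of a given maximum degree. Our exponent is large, and we do not try to optimize it.

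**Outline.** Circle packings give exponential bounds because a circle can have exponentially smaller neighbors. We start from a pattern of almost orthogonal circles, whose triangles are almost non-obtuse. Such triangles tolerate strongly nonlinear changes of coordinates, a feature familiar from drawings based on transversal structures [5].

We process the circles from large to small and *inflate* the clusters of tiny neighbors of each. Inflation creates polynomial distortion, which must not accumulate over nested clusters. So before each inflation we *correct* the distortion near the cluster, without exceeding a fixed bound elsewhere. Separating triangles are handled in Section 7.

The only substantial outside result we use is Thurston's circle pattern theorem. The final rounding step follows [8].

## 2. Conventions and reduction to triangulations

We may assume that $d$ exceeds a large absolute constant. We use three parameters $L$, $1/\mu$ and $1/\delta$. Each is a fixed power of $d$. They are chosen in this order, each a sufficiently large power of the previous one.

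- $C$, $O(\cdot)$ and $\asymp$ involve absolute constants that do not depend on these choices.
- $P\lesssim Q$ means $P\le L^CQ$, and $P\approx Q$ means $P\lesssim Q\lesssim P$.
- $\varepsilon$ denotes any quantity of absolute value at most $\delta^{1/C}\mu^{-C}$. It is negligible against any fixed power of $\mu$.
- "poly" means $d^{O(1)}$, with an exponent that may depend on all three choices.

A placement of the vertices of a triangulated disk is a drawing if all inner faces are positively oriented and the boundary is a simple polygon. This is the standard degree argument.

The *margin* of a positively oriented face is the largest sine of its angles. Other faces have margin $0$. Turning each side by at most $\varepsilon$ changes the margin by at most $\varepsilon$. The *distortion* $K(A)$ of a matrix is the ratio of its larger singular value to its smaller one. An orientation-preserving linear map changes margins by a factor of at most its distortion.

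A drawing of a triangulated disk is *$Q$-nice* if all angles of inner faces are at least $1/Q$ and adjacent edges have length ratio at most $Q$. It is *nice* if $Q$ is poly.

**Theorem 2.** *Every plane triangulation of maximum degree at most $d$ has a nice drawing.*

*Proof of Theorem 1 from Theorem 2.* Make the graph connected by joining the boundary components of each face in a path. In each face, insert a cycle with one new vertex for each corner and one for each side. Join each new vertex to its corner or to the two ends of its side, and triangulate the cycle in a zigzag. This gives a simple triangulation of maximum degree $O(d)$. Take a $Q$-nice drawing of it.

Let $l_q$ be the length of the shortest edge at a vertex $q$. Choose an integer power of two $h_q$ with $l_q/(200Q)<h_q\le l_q/(100Q)$, and move $q$ to a nearest point of $h_q\mathbb Z^2$. Each edge vector changes by at most $1/(50Q)$ of its length, so the drawing stays $2Q$-nice. If $qq'$ is an edge with $h_q\le h_{q'}$, its vector now lies in $h_q\mathbb Z^2$ and has length at most $400Q^2h_q$. ∎

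## 3. Almost orthogonal circle patterns

A *piece* is a plane triangulation $H$ with at least four vertices, maximum degree at most $d$, and no separating triangle. Name its outer vertices $v_S,v_E,v_W$ counterclockwise. Its *top vertex* is the third vertex of the inner face on $v_Wv_E$. Let $H'$ be obtained by subdividing $v_Wv_E$ with a vertex $v_N$ joined to the top vertex.

We use the following case of Thurston's theorem ([13, Theorem 13.7.1]; see also [3]), with all intersection angles equal to $\arccos\delta<\pi/2$.

> Suppose every null-homotopic 3-cycle of a triangulation of the torus bounds a face. Then there are radii $r_u>0$, unique up to scaling, such that the Euclidean triangles with side lengths
> $$|uw|^2=r_u^2+r_w^2+2\delta r_ur_w\tag{1}$$
> glue to a flat torus.

Tile the plane combinatorially by reflecting the quadrilateral $H'$ in its sides. Every 3-cycle of the tiling is a face, and all degrees are at most $4d$. Apply the theorem to a large torus quotient and lift to the plane. By uniqueness the reflections are isometries, so $H'$ is drawn in a rectangle.

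We identify vertices with their positions in this drawing, and $|e|$ always denotes length in this drawing. Let $D_u$ be the disk of radius $r_u$ about $u$. For adjacent $q,w$, equation (1) gives
$$0\le |qw|-r_w\le r_q(\delta+r_q/r_w).\tag{2}$$

**Lemma 3.**

(a) *$D_u$ lies in the union of the faces at $u$. Hence nonadjacent disks have disjoint interiors, and (1) holds with "$\ge$" for all $u\ne w$.*

(b) *Every point of a face lies at depth at least $r/12$ in one of its three disks, where $r$ is their smallest radius.*

(c) *The angle at $a$ of a face $abc$ has cosine $r_a^2/(|ab||ac|)+O(\delta)$.*

(d) *Nonadjacent disks $D_u,D_w$ are at distance at least $\delta^3\min(r_u,r_w)$.*

*Proof.* Write $P_u(z)=|z-u|^2-r_u^2$.

(a) For a face $uab$ and $z=\lambda a+(1-\lambda)b$ with $0\le\lambda\le1$, (1) gives $P_u(z)\ge(\lambda r_a-(1-\lambda)r_b)^2\ge0$.

(b) If $z$ has barycentric coordinates $\lambda_i$, then
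$$\sum\lambda_iP_i(z)=-\sum\lambda_i^2r_i^2+2\delta\sum_{i<j}\lambda_i\lambda_jr_ir_j\le-\frac r6\sum\lambda_ir_i.$$
So $P_i(z)\le-rr_i/6$ for some $i$, which gives the claim.

(c) By (1), $\langle b-a,c-a\rangle=r_a^2+\delta(r_ar_b+r_ar_c-r_br_c)$.

(d) Suppose not, and let $r=\min(r_u,r_w)$. Take an arc of $\partial D_u$ of length $\delta^{3/2}r$ starting at the point nearest to $D_w$. For $z$ on this arc, $\operatorname{dist}(z,D_w)\le C\delta^3r$. The unit vectors $n,n'$ from $z$ towards $u,w$ satisfy $|n+n'|\le C\delta^{3/2}$.

By (b), $z\in D_q$ for a neighbor $q$ of $u$. Expanding $|q-u|^2$ and $|q-w|^2$ about $z$ and using (a) gives
$$\langle q-z,n\rangle\le-\delta r_q,\qquad \langle q-z,n'\rangle\le C\delta^3r.$$
Adding these yields $r_q\le C\delta^2r$. But $4d$ such disks cannot cover the arc. ∎

Opposite sides of the rectangle are equal, which by (1) forces opposite corners to have equal radii. So the rectangle is a square. Put $v_S,v_N$ at $(0,\mp1)$ and $v_W,v_E$ at $(\mp1,0)$. By (1) and (a), the corner radii satisfy $1-2\delta\le r^2\le1$. By (a) again, every inner vertex lies within $O(\delta)$ of the origin and has radius at most $\sqrt{2\delta}$.

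### Runs

Let $\rho\le2\sqrt\delta\,r_v$. A *$\rho$-run of $v$* is a clockwise sequence $w_-,p_0,\dots,p_n,w_+$ of consecutive neighbors of $v$ in $H'$ such that $r_{p_j}\le\rho$, $r_{w_\pm}\ge\rho/2$, and $w_-,w_+$ are distinct and nonadjacent. The last condition is automatic if $\rho\le\delta^2r_v$: the neighbors' disks cover $\partial D_v$, and each covers an angle of at most $\pi-2\delta$.

Near a run we use conformal coordinates. Let $y=r_v\log(|z-v|/r_v)$, and let $x$ be $r_v$ times the clockwise angle at $v$ from $p_0$ to $z$. Within distance $100d\rho$ of the run, the derivative of this chart is within $\varepsilon$ of a fixed rotation. The *foot* of $(x,y)$ is $(x,0)$. The $p_j$ have abscissas $0=x_0<\dots<x_n=\ell\le3d\rho$.

We call the $p_j$ *run vertices*. A *pocket vertex* is a non-neighbor of $v$ with $0<y\le\delta^{1/3}\rho$ whose foot lies between those of $w_-$ and $w_+$. Run and pocket vertices are *local*, as are the edges and faces they span.

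The *size* $\hat y_q$ of a local vertex is $r_q$ for a run vertex and $y_q$ for a pocket vertex. Thus $r_q\le(1+\varepsilon)\hat y_q$. In computations with local faces we replace run vertices by their feet. By (2), this changes each edge by a fraction $\varepsilon$ of its length. A *wall edge* is a local edge whose ends are both adjacent to $w_-$, or both to $w_+$.

**Lemma 4.**

(a) *Some $p_j$ has radius at least $2\delta^4\rho$, and all have radius at least $\delta^{4d}\rho$. In particular $\ell\ge\delta^4\rho$ if $n\ge1$.*

(b) *For every non-neighbor $q$ of $v$ with $0<y_q\le\delta^{1/3}r_v$, some neighbor $p$ of $v$ has $r_p+|x_q-x_p|\le Cy_q$. If $q$ is a pocket vertex, then $p$ can be taken to be a run vertex, and $-\varepsilon y_q\le x_q\le\ell+\varepsilon y_q$.*

(c) *A pocket vertex $q$ adjacent to $w_-$ has $|x_q|\le\varepsilon y_q$, and symmetrically at $w_+$. Wall edges are within $\varepsilon$ of vertical.*

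(d) *Every neighbor of a local vertex of size at most $\delta^5\rho$ is local or is one of $v,w_\pm$.*

(e) *Label a local face so that $y_a\le y_b\le y_c$. After reflecting $x$ if necessary, $ba$ points at an angle $\phi_a\ge0$ below the positive $x$-direction, $bc$ points at an angle $\phi_c\ge0$ above it, and $\phi_a+\phi_c\le\pi/2+\varepsilon$. Moreover $y_b\le C\hat y_a$. If $y_b>0$, then*
$$\phi_a,\ |\pi/2-\phi_c|\le C\sqrt{y_b/y_c}+\varepsilon.$$

*Proof.* (a) Two nonconsecutive members of the run are nonadjacent. If both have radius at least $R$, then by Lemma 3(d) some member between them has radius at least $\delta^3R/(2d)\ge4\delta^4R$. Iterate.

(b) The foot $z$ of $q$ lies in a face $vpp'$, with $r_p\le r_{p'}$ say. Since $q$ is outside the interiors of $D_p$ and $D_{p'}$, the point $z$ has depth $O(y_q)$ in each. Lemma 3(b) gives $r_p\le Cy_q$.

Follow $\partial D_v$ from the foot of $p$ to the foot of $p'$. After length $O(r_p)$ it enters $D_{p'}$ almost orthogonally, and after a further length $t$ it is at depth at least $t/C$. So $|x_q-x_p|\le Cy_q$.

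For a pocket vertex, $p$ is too small to be $w_\pm$. If $x_q<0$, then $p=p_0$. By (2), $\partial D_{w_-}$ passes within $\varepsilon y_q$ of $p_0$. At pocket heights this circle is within $\varepsilon$ of vertical, so $x_q\ge-\varepsilon y_q$. The other end is symmetric.

(c) By (2), $q$ is within $\varepsilon y_q$ of $\partial D_{w_-}$, so (b) gives the first claim. Both ends of a wall edge $e$ have radius at most $\varepsilon\rho$; if $e=p_0q$, use $r_{p_0}\le|e|\le2y_q$. So both ends lie within $\varepsilon|e|$ of the almost vertical circle.

(d) The disk of such a neighbor $c\ne v$ comes within $C\delta^5\rho$ of the segment $[0,\ell]\times\{0\}$. If $c$ is not adjacent to $v$, Lemma 3(d) gives $r_c\le C\delta^2\rho$, so $c$ is a pocket vertex. If $c$ were a neighbor of $v$ outside the run, its disk, which crosses $\partial D_v$ almost orthogonally, would contain the foot of $w_-$ or $w_+$ in its interior. This contradicts Lemma 3(a).

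(e) The bound on $\phi_a+\phi_c$ is Lemma 3(c). An edge from a local vertex $q$ to a higher pocket vertex $c$ has length at most $(1+\varepsilon)(y_c+\hat y_q)$ and height at least $y_c-\hat y_q$. So it is within $C\sqrt{\hat y_q/y_c}+\varepsilon$ of vertical. This gives the last claim. If $y_b/\hat y_a$ were large, both $ab$ and $ac$ would point almost straight up, although by Lemma 3(c) they would be almost perpendicular. ∎

## 4. The inflation map

Both of our deformations have the form $\Phi(x,y)=(X(x,y),g(y))$ with $X_x>0$ and $g'>0$. Put $S=X_y/g'$. This is the inverse slope of the image of a vertical line.

Consider a face labeled as in Lemma 4(e). For $q\in\{a,c\}$ define:

- $\xi_q$, the mean of $X_x$ on the horizontal segment from $(x_b,y_q)$ to $q$;
- $\gamma_q$, the mean of $g'$ between $y_b$ and $y_q$;
- $S_q$, the mean of $S(x_b,\cdot)$ between $y_b$ and $y_q$, weighted by $g'$.

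Then
$$\Phi(q)-\Phi(b)=\xi_q(x_q-x_b)\,(1,0)+\gamma_q(y_q-y_b)\,(S_q,1).\tag{3}$$
So the signed area $\mathcal A$ of the straight triangle on the three image points satisfies
$$\frac{2\mathcal A}{\gamma_a\gamma_c|ba||bc|}=\frac{\xi_c}{\gamma_c}\sin\phi_a\cos\phi_c+\frac{\xi_a}{\gamma_a}\cos\phi_a\sin\phi_c+(S_c-S_a)\sin\phi_a\sin\phi_c.\tag{4}$$

**Lemma 5.** *There is an absolute $\eta_0>0$ with the following property. Suppose $\xi_a/\gamma_a\approx\xi_c/\gamma_c\approx1$ and $|S_c-S_a|\lesssim1$. Then $\mathcal A\gtrsim\gamma_a\gamma_c\operatorname{area}(abc)$ in each of these cases:*

1. *$y_b=0$;*
2. *$|S_c-S_a|\sqrt{y_b/y_c}\le\eta_0\min(\xi_a/\gamma_a,\xi_c/\gamma_c)$;*
3. *$y_b/y_c\le\eta_0$ and $|S_c-S_a|\sqrt{y_b/y_c}\le\eta_0\,\xi_a/\gamma_a$.*

*Proof.* The first two trigonometric products in (4) sum to $\sin(\phi_a+\phi_c)$, and each is at least $-\varepsilon\sin(\phi_a+\phi_c)$. The third is zero if $y_b=0$. Otherwise, by Lemma 4(e), it is at most $(C\sqrt{y_b/y_c}+\varepsilon)\sin(\phi_a+\phi_c)$. In case 3 we also have $\cos\phi_a\sin\phi_c\ge1/2$. So in every case the right side of (4) is $\gtrsim\sin(\phi_a+\phi_c)$. ∎

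Fix $T=d^{20}$, $\theta=T^{-7}$ and $Z=d^4$, and write $m(y)=1+1/y$. For an edge $e$, let $\Phi(e)$ be the segment between the images of its ends.

In the next lemma and its proof, $\lesssim$ and $\approx$ hide only factors $d^C$, **independent of $L$**. Lemma 5 holds with this meaning too.

**Lemma 6.** *Take a run with $n\ge1$, and use as the unit of length any $s\in[\delta^{10}\rho,\rho/\delta]$. Suppose*
$$|f_j|\le2,\qquad f_{j+1}-f_j\ge\frac1{2d}-(x_{j+1}-x_j).$$
*Put $u_j=x_j+\theta f_j$ and $\Phi(p_j)=(u_j,0)$. Then one can define $\Phi=(X,g)$ on $\{|x|\le\delta^{-11},\ y\ge e^{-d^2}\}$, which contains all pocket vertices, so that:*

(a) *$|X-x|\le5\theta$, $g\ge Z-Cd^2$, and $g(y)=Z-1+y$ for $y\ge1$. At pocket vertices with $y\ge2$ we have $X=x$. If all pocket vertices have $y<1$, then $|X-x|\le C\theta/d^2$.*

(b) *Local faces get margin $\gtrsim1$. A local edge $e$ with an end $q$ has $|\Phi(e)|\approx|e|\,m(\max(|e|,\hat y_q))$.*

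(c) *Let $q$ be a pocket vertex with $r_q\le y_q/2$. Within distance $y_q/50$ of $q$, the map $\Phi$ is smooth, both its singular values are $\approx m(y_q)$, and $\|\Phi''\|\lesssim m(y_q)/y_q$. On this ball $X=x$ wherever $y\ge2$.*

(d) *The image $(\Delta X,\Delta Y)$ of an upward wall edge has $|\Delta X|\le C\theta Z^{-1}\Delta Y$. If $\ell\ge1$ and $f_0=f_n=0$, then $|\Delta X|\le\varepsilon\Delta Y$.*

*Proof.* The domain contains the pocket vertices by Lemma 4(a,b). The idea is that at height $t$, the image of the vertical line through $x$ aims at a target $(\beta_t(x),0)$. The targets separate the $x_j$ more sharply as $t$ decreases. Near a face, they change only at heights where $g$ moves very slowly.

**The function $g$.** Call the intervals $[T^{-6k-5},T^{-6k-1}]$, $k\ge0$, *pauses*. Choose a smooth function $\omega$ such that:

- $\omega(y)=y$ for $y\ge1$, and $1/T\le\omega\le1$ for $y\le1$;
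- $\omega(T^{-6k})=1$ for all $k\ge0$, and $\omega=1/T$ on the pauses;
- $\log\omega$ is 2-Lipschitz as a function of $\log y$.

Set $g(1)=Z$ and $g'=\omega(y)/y$. Then $g'\approx m$, and $g\ge Z-d^2$ on our domain.

**The targets.** Put $\epsilon_k=T^{-6k-6}$ and
$$\varphi_k(x)=d^{-5}\sum_j\big((x-x_j)^2+\epsilon_k^2\big)^{-1/2}.$$
We need only $k\le k^*$, where $k^*$ is the least integer with $T^{-6k^*}\le e^{-d^2}$. The integral of $\varphi_{k^*}$ over our range of $x$ is $O(d^{-2})$.

Define $f$ by requiring that $f(x_j)=f_j$, and that $f'-\varphi_{k^*}$ be constant on each $[x_j,x_{j+1}]$ and zero outside $[0,\ell]$. Then $|f|\le3$ and $f'\ge\varphi_k-1$ for all $k\le k^*$.

Choose a set $N_k$ of nodes, with consecutive gaps in $[\epsilon_k/4,\epsilon_k]$, containing every $x_j$ with $r_{p_j}\ge\epsilon_k$. If $\ell\ge1$, include $0$ and $\ell$ as well. Let $h_j$ be the largest height of a pocket neighbor of $p_j$, or $0$ if there is none.

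Let $f_{k,t}$ agree with $f$ on $N_k\cup\{x_j:h_j\ge t\}$. On each gap of this set, let its derivative be $\varphi_k-1$ plus a multiple of a fixed smooth nonnegative bump rescaled to that gap. The multiple is nonnegative, and $|f_{k,t}|\le5$.

Call the intervals $[T^{-6k-3},2T^{-6k-3}]$ *switches*. Above the first switch let $\tilde f_t=f_{0,t}$. As $t$ decreases through the $k$th switch, pass from $f_{k,t}$ to $f_{k+1,t}$ by convex combinations, with a fixed smooth profile in $\log t$. Between switches keep the index fixed. Let $k(t)$ be the least index in use at $t$. Then $\epsilon_{k(t)}\le t/T^3$.

Call $x_j$ *exceptional at $t$* if $h_j\ge t$ and $r_{p_j}<\epsilon_{k(t)}$. Take smooth $[0,1]$-valued functions $\zeta$ and $\psi$, where $\zeta(t)=1$ for $t\le1$, $\zeta(t)=0$ for $t\ge2$, $\psi(0)=1$, and $\psi$ is supported in $[-1,1]$. Define
$$\zeta_t(x)=1-(1-\zeta(t))\prod_{x_j\text{ exceptional at }t}\Big(1-\psi\Big(\frac{x-x_j}{\epsilon_0}\Big)\Big),$$
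$$\beta_t(x)=x+\theta\,\zeta_t(x)\tilde f_t(x).$$
Since $|\zeta_t'|\le Cd/\epsilon_0$, we have:

- **(P1)** $|\beta_t-x|\le5\theta$ and $\beta_t'\ge1/2$. For $t\le1$, also $\beta_t'\ge\theta\varphi_{k(t)}$.
- **(P2)** If $t\le h_j$, then $\beta_t(x_j)=u_j$, unless $t>1$ and $r_{p_j}\ge\epsilon_0$. In that case the error is $O(\theta)$.

Finally let $d\nu=g'(t)g(t)^{-2}dt$ and
$$X(x,y)=g(y)\int_y^\infty\beta_t(x)\,d\nu.$$
This is a weighted mean of the $\beta_t(x)$ over $t>y$. Differentiating gives $S=(X-\beta_y)/g$. Hence $|S|\le C\theta/Z$. Also, $S(x,\cdot)$ is constant on any interval on which $\beta_t(x)$ is constant in $t$.

**Exceptional points stay away from vertices.** We claim that if $q$ is a pocket vertex and $x_j$ is exceptional at some $t>y_q$, then
$$|x_q-x_j|\ge y_q/10.\tag{5}$$
If $r_q\le y_q/2$, we claim the same for $t>0.9y_q$.

Let $c$ be the neighbor of $p_j$ at height $h_j\ge T^3r_{p_j}$. It lies almost vertically above $p_j$, and $r_c>y_c/2$. By (2), $\partial D_c$ passes within $r_{p_j}/100$ of $p_j$. So the interiors of $D_{p_j}$ and $D_c$ cover the cone $\{|x-x_j|\le y/10,\ y\le1.5h_j\}$. Under either hypothesis $q\ne c$, so $q$ is outside this cone. This proves (5).

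For these $t$, we draw two consequences.

- **(P3)** On $|x-x_q|\le y_q/50$ we have $\beta_t'\lesssim m(y_q)$ and $|\beta_t''|\lesssim m(y_q)/y_q$, and $\beta_t(x)=x$ if $t\ge2$. Indeed, when $y_q\le3$, every interpolation gap meeting this interval has length $\gtrsim y_q$, by (5).
- **(P4)** If also $t\le T^2y_q$, the exceptional points have no effect on $\beta_t$ on this interval. Indeed, their effect extends only to distance $\epsilon_{k(t)}\le y_q/T$.

Part (a) follows. For its last sentence, note that the weight of $\{t\le2\}$ in the mean defining $X$ is $O(d^2/Z)$.

**Horizontal stretching.** Let $q$ be a pocket vertex and $|x-x_q|\le Cy_q$. By Lemma 4(b), $\varphi_k(x)\ge d^{-5}/(Cy_q)$ whenever $\epsilon_k\le y_q$. We always have $X_x\ge1/2$. Using this when $y_q\ge1/2$, and integrating (P1) over $[y_q,2y_q]$ otherwise, we get
$$X_x(x,y_q)\ge\frac{\theta}{Cd^5Z}\,g'(y_q).\tag{6}$$
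If $y_q$ is in the $k$th pause, integrate over $[T^{-6k}/2,T^{-6k}]$ instead. This gains a factor $T$:
$$X_x(x,y_q)\ge\frac{T\theta}{Cd^5Z}\,g'(y_q).\tag{7}$$
By (6), (P3) and $|X-x|\le5\theta$, the mean of $X_x$ between $(x,y_q)$ and $q$ is $\approx m(y_q)$. The argument for (6) applies throughout the ball in (c). Together with (P3) and (P4), it proves (c).

**Edges.** For an edge $e$ between pocket vertices with upper end $c$, we have $\xi_c\approx\gamma_c\approx m(y_c)$ in (3). So $|\Phi(e)|\approx m(y_c)|e|$. A local edge at a run vertex has $|\Phi(e)|\approx1+|e|$, directly from (a) and the choice of the $u_j$. These are the length estimates in (b).

The first claim of (d) follows from (3), (a) and Lemma 4(c). For the second, we have $\beta_t(0)=0$ for all $t$. If $q$ is a pocket neighbor of $w_-$, then (P3) gives $|\beta_t(x_q)|\le\varepsilon(1+y_q)$ for $t>y_q$. Hence $|X(q)|\le\varepsilon(1+y_q)$, and $|S|\le\varepsilon$ on the vertical ray above $q$. This proves the claim at $w_-$, and $w_+$ is symmetric.

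**Faces with no run vertex.** We check Lemma 5. Recall that $|S_c-S_a|\le C\theta/Z$ and $y_b\le Cy_a$. If $y_c\ge Ty_b$, case 3 applies by (6).

Otherwise, by (P4), we may ignore the exceptional points for $y_a<t<y_c$ without moving the three image points. Then case 2 applies, for one of three reasons.

- If $[y_a,y_c]$ meets a switch, it lies in a pause. Use (7), together with $\gamma_a\le g'(y_a)$ and $\gamma_c\le C(\log T)g'(y_c)$.
- If it meets $[1,2]$, both ratios $\xi/\gamma$ are at least $1/(CT)$, which is much larger than $\theta$.
- If it meets neither, then $S_a=S_c$.

So $\mathcal A\gtrsim m(y_b)m(y_c)\operatorname{area}(abc)$. If $y_c\le Cy_b$, all three sides are stretched by $\approx m(y_c)$, and the margin is $\gtrsim1$. Otherwise the angle at $b$ is close to $\pi/2$, and the sine of its image is $\gtrsim1$.

**Faces with one run vertex $a=p_j$.** Write $r=r_a$. Then $y_b\le Cr$ and $|ab|\asymp r\le|ac|$. So $\sin(\phi_a+\phi_c)\ge1/C$. The identity
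$$\frac{X(x,y)-u_j}{g(y)}=\int_y^\infty(\beta_t(x)-u_j)\,d\nu$$
gives
$$2\mathcal A=|bc|\,\big[g(y_b)\,\xi_c\cos\phi_c+\gamma_cB\sin\phi_c\big],$$
where $B$ is the $\nu$-mean of $u_j-\beta_t(x_b)$ over $[y_b,y_c]$. Property (P2) applies on this interval. It suffices to show that the bracket is $\gtrsim(1+r)m(y_c)$, since then the image angle at $b$ has sine $\gtrsim1$.

First suppose $\cos\phi_a\ge1/10$. Then $x_j-x_b\ge r/C$. By (P1) and (P2), $u_j-\beta_t(x_b)\ge r/C$ throughout the interval. If $r<1/T$, then for $t\le Tr$ it is also at least $\theta\int_{x_b}^{x_j}\varphi_{k(t)}\gtrsim1$, and these $t$ carry a fraction $\gtrsim1$ of the $\nu$-mass of $[y_b,y_c]$. So in all cases $B\gtrsim1+r$. Also $g(y_b)\gtrsim(1+r)\sin\phi_a$. The required bound follows, since a negative $\cos\phi_c$ is at least $-\varepsilon$.

Now suppose $\cos\phi_a<1/10$. Then $\phi_c\le0.11$, $y_c\le2y_b$ and $y_b\asymp r$. The first term of the bracket is $\gtrsim(1+r)m(y_c)$, and it is also at least $Z/10$. Since $x_j-x_b\ge-\varepsilon y_b$, (P1) and (P3) give $B\ge-\varepsilon(1+r)$, apart from the error in (P2). That error is $O(\theta)$ and occurs only if $y_b\ge1/2$, when $\gamma_c\le2$. So any negative contribution of the second term is less than half the first.

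**Faces with two run vertices.** The image has a horizontal base in the correct order and height $g(y_c)\approx1+y_c$. By Lemma 3(c), one of the two edges at $c$ has length $O(y_c)$. Its image has length $\lesssim1+y_c$, so the margin is $\gtrsim1$. ∎

We now **choose $L$** to be a power of $d$ exceeding 40 times the distortion bound in Lemma 6(c).

## 5. Correction and inflation

We will modify a map $F$ whose values at the vertices give the current drawing. It need be smooth only on specified balls. We call $F$ *regular* on a ball of radius $R$ if it is smooth there, with
$$\det F'>0,\qquad K(F')\le L,\qquad \|F''\|\le\|F'\|/R.$$
On the concentric ball of radius $\varepsilon R$, the derivative is then constant up to relative error $\varepsilon$.

For a $\rho$-run of $v$, let $A=F'(p_0)$ in the coordinates of the run, and let $s=\delta^{10}\rho$. The run is *ready* if:

- $\rho\le\delta^2r_v$, and $F$ is regular on the ball of radius $\rho/\delta$ about $p_0$;
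- all faces have margin at least $\mu^2$;
- every edge $e$ at a local vertex has $|F(e)|\ge\mu^2\|A\|\min(|e|,\rho)$.

The *box* of the run is $\{-\rho/10<x<\ell+\rho/10,\ |y|<2s\}$. By Lemma 4(b), all vertices in it are local, and no vertex is within $s$ of its bottom or its vertical sides. We allow $F$ to become discontinuous along these three sides.

Both operations below move only run vertices and vertices in the box, each by $\lesssim\|A\|s$. By readiness, the image of an edge with $|e|\ge s/\delta$ changes by a fraction $\varepsilon$ of its length. Lemma 4(d) therefore gives the following.

> $(*)$ In a nonlocal face every side turns by at most $\varepsilon$, with two possible exceptions: an edge $p_jp_{j+1}$ opposite $v$, and a wall edge opposite $w_\pm$ whose ends have size $O(s/\delta)$.

Let $e_1,e_2$ be the coordinate vectors. The two *corner angles* of the run are the angles that $Ae_1$ makes with $F(p_0)-F(w_-)$ and with $F(w_+)-F(p_n)$.

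**Lemma 7 (correction).** *Suppose a run is ready, $K(A)\ge25$, and both corner angles are at most $2\pi/3$. Then $F$ can be changed in the box, smoothly across its top side, so that:*

(a) *In the box, $\det F'>0$, $K(F')\le L$, $\|F'\|\approx\|A\|$ and $\|F''\|\lesssim\|A\|/s$. The direction of $F'e_2$ is within $\pi/4+\varepsilon$ of $Ae_2$. Where $y\le\delta s$, we have $K(F')\le3$.*

(b) *Edge lengths are multiplied by factors $\approx1$, and margins by factors $\gtrsim1$.*

*Proof.* To a point $z=S+ih$ of the hyperbolic upper half-plane associate
$$M(z)=\begin{pmatrix}1&S/h\\0&1/h\end{pmatrix}.$$
Then $K+1/K=(S^2+h^2+1)/h$, so $\log K(M(z))=\operatorname{dist}(z,i)$.

After a similarity of the target, $A=M(S_0+ih_0)$. Let $S_1$ be the point of $[-1,1]$ nearest to $S_0$. Follow the geodesic from $S_0+ih_0$ to $S_1+i$. Along it $S$ is monotone. Its start is at distance more than $3$ from $i$, and its end is at distance less than $1$. By convexity of distance, after length $\tau$ the value of $\log K$ has dropped by at least $\tau/2$.

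Let $z(y)=S(y)+ih(y)$ stay at the start for $y\ge s$. As $y$ decreases, let it move smoothly along the geodesic with speed at most $\eta$ per unit of $\log y$, where $\eta$ is a small absolute constant. It reaches the end by $y=sL^{-C}$ and stays there. Let $\Phi$ be the map with $\Phi'=M(z(y))$ that equals $A$ for $y\ge s$. Add $\Phi-A$ to $F$ in the box.

Everything in (a) is immediate except $K(F')\le L$. The new derivative is $A(I+E+G)$, where $A(I+E)$ is the old derivative, $\|E\|\le\varepsilon$, and $A(I+G)=M(z(y))$. If $z(y)$ has moved a distance $\tau\le1$, then $\|G\|\le C\tau$.

Since $K(A)\ge25$, the function $k(B)=\log K(AB)$ has first and second derivatives bounded by an absolute constant near $I$. This follows from the formula $K+1/K=\|\cdot\|_{\rm Frob}^2/\det$. Hence, for $\tau$ below a small absolute constant,
$$k(I+E+G)-k(I+E)\le k(I+G)-k(I)+C\|E\|\|G\|\le-\tau/2+\varepsilon\tau\le0.$$
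For larger $\tau$, the gain $\tau/2$ exceeds the error $\varepsilon$ caused by $E$. So the distortion does not increase anywhere.

For (b), first consider local faces. The map $\Phi$ is $L^C$-bi-Lipschitz, and the new $F$ differs from it on a local edge $e$ by at most $\varepsilon|e|$. We apply Lemma 5 to $\Phi$, and may assume $y_b>0$. For $0<y\le y'$, the speed bound gives
$$(y'/y)^{-\eta}\le h(y)/h(y')\le(y'/y)^\eta,$$
$$|S(y)-S(y')|\le\big((y'/y)^\eta-1\big)\min(h(y),h(y')).$$
Thus $\xi_a=\xi_c=1$, $\gamma_a\asymp1/h(y_b)$ and $\gamma_c\asymp1/h(y_c)$. Also
$$|S_c-S_a|\le C\eta\sqrt{y_c/y_b}\,\min(h(y_b),h(y_c)).$$
Case 2 of Lemma 5 applies when $\eta$ is small, so local faces get margin $\gtrsim1$.

It remains to treat the exceptions in $(*)$. An edge $p_jp_{j+1}$ keeps its direction up to $\varepsilon$. Consider a wall edge opposite $w_-$. Let $\psi\in(0,\pi)$ be the argument of $Ae_2$, and let $\chi\in[-2\pi/3,2\pi/3]$ be the argument of $F(p_0)-F(w_-)$.

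The two long sides of the face have direction $\chi+\varepsilon$, before and after the change. The old margin is $\sin(\psi-\chi)+\varepsilon$, with $0<\psi-\chi<\pi$. The new direction of the wall edge is $\psi'+\varepsilon$, where $\psi'$ lies between $\psi$ and the nearest point of $[\pi/4,3\pi/4]$. Therefore
$$\sin(\psi'-\chi)\ge\min\big(\sin(\psi-\chi),\ \sin(\pi/12)\big).$$
The end at $w_+$ is symmetric. ∎

**Lemma 8 (inflation).** *Suppose a run is ready, $n\ge1$, and $K(A)\le31$. Then $F$ can be changed in the box and at the run vertices so that:*

(a) *For each pocket vertex $q$ with $r_q\le y_q/2$, the map $F$ is regular on the ball of radius $\delta y_q$ about $q$, and $\|F'(q)\|\approx\|A\|(1+s/y_q)$.*

(b) *The length of an edge $e$ at a local vertex $q$ is multiplied by $\approx1+s/\max(|e|,\hat y_q)$. Margins are multiplied by factors $\gtrsim1$.*

*Proof.* Use $s$ as the unit, so $\ell\ge1$ by Lemma 4(a). Apply Lemma 6 with $f_j=j/n-x_j/\ell$. Add $A(\Phi(z)-z-(0,Z-1))$ to $F$ at the points $z$ of the box where $\Phi$ is defined. At a run vertex use instead $\Phi(p_j)$, with $z$ its foot.

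The new image of a local edge is $A\Phi(e)$, with error $\varepsilon\|A\||e|$. So Lemma 6(b,c) and the choice of $L$ give (a), and give (b) for local edges and faces. The two exceptional kinds of edge in $(*)$ also turn by at most $\varepsilon$. Indeed, $\Phi$ keeps $p_jp_{j+1}$ horizontal, and by Lemma 6(d) it keeps wall edges almost vertical. ∎

Either operation can be applied simultaneously to several runs with disjoint boxes and disjoint sets of local vertices. Each face is affected by at most three of them, and an edge joining local vertices of different runs changes by a fraction $\varepsilon$.

## 6. Drawing a piece

We process the vertices of $H'$ one per *round*. Let $\sigma(z)$ be the distance from $z$ to the union of the disks of the processed vertices. Put $\kappa=\delta^{20}$. A vertex $q$ is *free* if $r_q<\kappa\sigma(q)$.

Each vertex carries a scale $\alpha(q)>0$. For an edge $e$ at $q$, define
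$$R(q,e)=\frac{|F(e)|}{\alpha(q)\min(|e|,\ \sigma(q)+r_q)}.$$
We maintain two invariants.

- **(I1)** For each free $q$, the map $F$ is regular on the ball of radius $\kappa\sigma(q)$ about $q$, and $\alpha(q)=\|F'(q)\|$.
- **(I2)** All margins and all ratios $R(q,e)$ are at least $\mu$.

**Lemma 9.** *Assume (I1) and (I2). Let $v$ be unprocessed, with $r_v\ge r_u/2$ for every unprocessed $u$. We can update $F$ and $\alpha$ so that (I1) holds with $v$ processed, and:*

(a) *$F(q)$ and $\alpha(q)$ change only for free $q$ with $\operatorname{dist}(q,D_v)\le\delta\kappa\sigma(q)$, where "free" and $\sigma$ refer to the start of the round;*

(b) *margins are multiplied by factors $\gtrsim1$;*

(c) *each $R(q,e)$ is multiplied by a factor between $L^{-C}$ and $\delta^{-C}$.*

*Proof.* Put $\hat\sigma=\min(\sigma,r_v)$. Consider the maximal sequences of consecutive neighbors $p$ of $v$ with $r_p\le\kappa^2\hat\sigma(p)$. Since $\hat\sigma$ is 1-Lipschitz, each gives a $\rho_1$-run with $\rho_1=1.1\kappa^2\hat\sigma(p_0)$.

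For each such run put $\rho_i=\kappa^{i-1}\rho_1$. Its maximal consecutive subsequences with radii at most $\rho_3$, or at most $\rho_4$, give $\rho_3$-runs and $\rho_4$-runs of $v$. We take three steps, at scales $\rho_2$, $\rho_3$ and $\rho_4$.

All runs used will be ready. The conditions on margins and lengths follow from (I1), (I2) and Lemma 7(b). Regularity follows from (I1) and Lemma 7(a): after a correction, $F$ is regular on each ball of radius at most $\delta s$ that is centered at a vertex and meets the box.

Within a step, the boxes are disjoint, and so are the sets of local vertices. For runs of $v$, they are separated by the feet of the bounding vertices. In Step 1 they lie within $O(d\rho_2)$ of distinct ends of $\rho_1$-runs, and these ends are at least $\delta^4\rho_1/2$ apart by Lemma 4(a).

**Step 1: prepare the corners.** Consider an end of a $\rho_1$-run, with bounding vertex $w$ and adjacent run vertex $u$. Suppose $r_u\le\rho_3$. Starting at $u$ and moving away from $v$, take the neighbors of $w$ for as long as their radii are at most $\rho_2$. This gives a $\rho_2$-run of $w$, bounded by $v$ and some vertex $w'$. By Lemma 3(d), $r_{w'}\le Cd\rho_2/\delta^3\le\varepsilon\rho_1$. Since $F$ is almost affine at this scale, the corner angle at $w'$ is at most $\varepsilon$.

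*Claim.* At $u$, either the run of $v$ or the run of $w$ has corner angle at most $\pi/2+\varepsilon$.

Let $\tau_v$ and $\tau_w$ be the unit tangents of $\partial D_v$ and $\partial D_w$ at their crossing near $u$, each pointing out of the other disk. By symmetry assume that $(\tau_v,\tau_w)$ is positively oriented. Measure arguments from $F'(u)\tau_v$. Let $\psi\in(0,\pi)$, $\chi$ and $\chi'$ be the arguments of
$$F'(u)\tau_w,\qquad F(u)-F(w),\qquad F(u)-F(v).$$

Consider the faces on $uw$ and $uv$ other than $uvw$. By Lemma 3(d), their third vertices have radius $O(\rho_3/\delta^3)$. So their short sides leave $u$ in directions $\tau_w$ and $\tau_v$, up to $\varepsilon$. These faces have margin at least $\mu$, so we may take $\psi-\pi<\chi<\psi$ and $0<\chi'<\pi$. The face $uvw$ then gives $0<\chi'-\chi<\pi$. Checking the four sign patterns shows that
$$|\chi|+|\chi'-\psi|<\pi.$$
The two summands are the two corner angles, up to $\varepsilon$. This proves the claim.

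If $K(F'(u))\ge26$ and the run of $v$ has corner angle greater than $0.6\pi$ at $u$, apply Lemma 7 to the run of $w$. Do this at every such end.

**Step 2: correct.** Apply Lemma 7 to every $\rho_3$-run of $v$ with $K(A)\ge30$. We must check its corner angles.

Suppose an end of this run is also an end of the $\rho_1$-run. Step 1 did nothing there, since otherwise $K(A)\le3$. So the corner angle is at most $0.6\pi+\varepsilon$.

At any other end, the bounding vertex belongs to the $\rho_1$-run. The path formed by the vertices of that run is almost tangent to $\partial D_v$, and it leaves the boxes of Step 1 only through their top sides. Along this path, Step 1 turned the image of the tangent direction by at most $\pi/4+\varepsilon$. Integrating along the edge at this end shows that the corner angle is at most $\pi/2+\varepsilon$.

**Step 3: inflate.** Every $\rho_4$-run of $v$ now has $K(A)\le31$. Apply Lemma 8 to each one with $n\ge1$.

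**Verification.** Let $\sigma'=\min(\sigma,\operatorname{dist}(\cdot,D_v))$. If $q$ is still free, set $\alpha(q)=\|F'(q)\|$. Otherwise multiply $\alpha(q)$ by $1+s/\hat y_q$ if $q$ is local for an inflated run, and leave it unchanged if not.

Let $q$ be still free. If it is a pocket vertex of an inflated run, (I1) follows from Lemma 8(a). Otherwise Step 3 does not affect its ball of radius $\kappa\sigma'(q)$. If this ball meets the box of a corrected $\rho$-run, its radius is at most $10d\kappa\rho\le\delta s$, so $F$ is regular on it. If it meets no such box, $F$ is unchanged on it. This proves (I1).

Part (a) holds because all changes occur at local vertices within $10d\rho_1$ of a $\rho_1$-run. Part (b) follows from Lemmas 7 and 8.

For (c), Steps 1 and 2 change edge lengths and $\|F'\|$ by factors $\approx1$. Suppose first that $q$ is local for an inflated run. Then $\sigma'(q)+r_q\asymp\hat y_q$, so $R(q,e)$ is multiplied by
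$$\approx\ \frac{1+s/\max(|e|,\hat y_q)}{1+s/\hat y_q}\cdot\frac{\min(|e|,\sigma(q)+r_q)}{\min(|e|,\hat y_q)}.$$
This expression is $1$ if $|e|\le\hat y_q$. Otherwise it equals
$$\frac{(1+s/|e|)\min(|e|,\sigma(q)+r_q)}{\hat y_q+s}.$$
This lies between $1$ and $\delta^{-C}$, because $\sigma(q)\ge\hat y_q+s$, $|e|\le4r_v$ and $\hat\sigma(q)\le\delta^{-C}s$.

For any other $q$, both $\alpha(q)$ and $|F(e)|$ change by factors $\approx1$; for Step 3 this uses Lemma 4(d). Also $\sigma'(q)+r_q\ge\kappa^6\hat\sigma(q)$, since otherwise Lemma 4(a,b) would make $q$ local for an inflated run. Either $|e|\le4r_v$, or $e$ has a previously processed end and $\sigma(q)\le r_q$. In both cases the minimum in the definition of $R$ decreases by a factor of at most $C\kappa^{-6}$. ∎

**Lemma 10.** *Start from a state satisfying (I1), with all margins $\gtrsim1$ and all $R(q,e)\approx1$. Process the remaining vertices in order of decreasing radius. Then (I2) holds throughout. At the end, all angles are at least $1/\mathrm{poly}$, and adjacent edges have length ratio at most poly.*

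*Proof.* Fix a face, with diameter $\lambda$ in the circle pattern. We follow its margin and its six ratios $R(q,e)$.

As long as some vertex $q$ of the face has $\lambda\le\delta\kappa\sigma(q)$, the map $F$ is almost affine on the face by (I1). Then its margin is $\gtrsim1$ and its ratios are $\approx1$, however many rounds have passed.

Once this condition fails, Lemma 9(a) shows that a later round affects these quantities only if $D_v$ is within $\lambda$ of the face. After a vertex of the face has been processed, all three vertices have $\sigma(q)\le r_q$. From then on the face does not move, and its ratios change by a total factor of at most $2$. Until then, every vertex $v$ being processed has $r_v\ge\lambda/2$.

Only $O(1)$ disks of radius at least $\lambda/2$ come within $\lambda$ of the face. For radii at most $100\lambda$, this holds because their centers are $\lambda/2$-separated. For larger radii, Lemma 3(a) shows that any two centers subtend an angle greater than $\pi/3$ at a vertex of the face.

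So the losses in Lemma 9 are incurred only $O(1)$ times after the last state in which the initial bounds held. The margin and the ratios therefore stay above $L^{-C}$, with $C$ independent of $\mu$ and $\delta$. We **choose $\mu$** below this bound, which maintains (I2) by induction. The ratios also stay below $\delta^{-C}$.

At the end $\sigma$ vanishes at every vertex. So all edges at $q$ have length within a poly factor of $\alpha(q)r_q$. With the margin bound, this bounds all angles. ∎

We need two kinds of drawings of a piece.

**Proposition 11.** *Let $H$ be a piece, and let $v_W,p_0,\dots,p_n,v_E$ be the neighbors of $v_S$ in order.*

(A) *For any integers $0\le i_W<i_0<\dots<i_n<i_E\le d$, the graph $H-v_S$ has a nice drawing with $p_j=(i_j,0)$, $v_W=(i_W,1)$ and $v_E=(i_E,1)$.*

(B) *The graph $H'$ has a nice drawing with $v_S,v_N=(0,\mp1)$ and $v_W,v_E=(\mp1,0)$, in which all margins are at least $\mu$ and all inner vertices are within $\mu/100$ of the origin.*

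*Proof.* (B) Apply Lemma 10 with $F$ the identity, no vertex processed, and $\sigma=\infty$. The outer vertices never move. By the proof of Lemma 10, an inner neighbor of an outer vertex moves $O(1)$ times. Each move is a fraction $\varepsilon$ of the edge joining them, so it stays within $\varepsilon$ of the origin. The other inner vertices lie in the convex hull of these neighbors.

(A) The case $H=K_4$ is trivial, so assume $n\ge1$. The neighbors of $v_S$ form a $\rho$-run with $\rho=1.5\sqrt\delta$, and all inner vertices are local. Apply Lemma 6 with $s=\rho/\delta$ and
$$f_j=(i_j-i_0)/d-x_j/\theta.$$
In these units, all inner vertices have coordinates of size $\varepsilon$. Let $F$ be $\Phi$ followed by $(X,Y)\mapsto(i_0+dX/\theta,\ Y/Z)$. We take $L$ large enough to cover the distortion of this composition too.

Now $F(p_j)=(i_j,0)$. Pocket vertices have abscissa $i_0+O(1/d)$ and ordinate between $1-Cd^{-2}$ and $1-d^{-5}$. Wall edges have inverse slope $O(d)$, so their lines cross height $1$ at abscissa $i_0+O(1/d)$.

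Place $v_W$ and $v_E$ as required, $v_N$ at $(i_0,1)$, and $v_S$ at $(i_0,-d^2)$. By these estimates, all faces at outer vertices have margin $\gtrsim1$. So do the other faces, by Lemma 6(b).

Declare $v_S$ processed, and return to the original unit of length. Set $\alpha(q)=\|F'(q)\|$ at free vertices, $\alpha(q)=1/\hat y_q$ at the other inner vertices, and $\alpha=1$ at outer vertices. Lemma 6(b,c) gives (I1) and $R\approx1$. Apply Lemma 10. The outer vertices and the $p_j$ are not free, so they do not move. Finally delete $v_S$ and merge the two faces at $v_N$. ∎

## 7. Separating triangles

Let $G$ be a plane triangulation of maximum degree at most $d$. A triangle of $G$ is *occupied* if it has vertices of $G$ inside it. An occupied triangle $\Delta$ determines a piece $H(\Delta)$: take everything on and inside $\Delta$, and delete the interiors of all other triangles inside it.

A *filling* of $\Delta$ is a subgraph of $G$ that triangulates $\Delta$ and has an inner vertex. Below, "face" means inner face.

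**Lemma 12.** *Every occupied triangle $\Delta$ has a filling that admits a nice drawing and whose occupied faces share no vertex with $\Delta$.*

*Proof.* Fix a corner $v$ of $\Delta$. We first find a nicely drawn filling in which no occupied face contains $v$.

Number the neighbors of $v$ on and inside $\Delta$ consecutively from $0$. Neighbor number $i$ will have abscissa $i$. Put the two extreme neighbors at height $0$.

Whenever $vab$ is an occupied face of the part constructed so far, draw $H(vab)-v$ by Proposition 11(A), with the prescribed abscissas. Attach it below $ab$ by a map $(x,y)\mapsto(x,\ y+\lambda x+\lambda')$.

The range of indices shrinks at each level, so the recursion has depth at most $d$. At each level, the slopes of the edges joining consecutive neighbors of $v$ change by at most $1$, and the minimum height drops by at most $1$. Thus $|\lambda|\le d$ always, and all heights lie in $[-d,0]$.

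So every piece is still drawn nicely. A vertex in several pieces is a neighbor of $v$, and in each of them it has an edge of length between $1$ and poly. Placing $v$ at $(0,-d^4)$ completes a nice drawing.

Now apply this construction to every occupied face containing the second corner of $\Delta$, with that corner as $v$. Insert the results by affine maps. Then do the same for the third corner. In both rounds the affine maps have poly distortion, so the drawing remains nice. ∎

Repeated affine insertion would accumulate distortion. We avoid this by alternating between the next two lemmas.

**Lemma 13.** *There is $Q=\mathrm{poly}$ with the following property. Suppose an occupied triangle is drawn with margin at least $\mu/10$ and side ratio at most $N$. Then the filling of Lemma 12 can be drawn in it so that the drawing is $(dN)^{O(1)}$-nice and all occupied faces have angles at least $1/Q$. The number $Q$ does not depend on $N$.*

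*Proof.* After an affine map of distortion $O(1/\mu)$, the triangle has corners $(0,0)$, $(1,0)$ and $(0,N')$, with $1\le N'\le N$. Draw the filling nicely in the triangle $(0,0),(1,0),(0,1)$. By niceness of the faces at $(0,1)$, all other vertices have $y\le1-1/\mathrm{poly}$. Apply the projective map
$$(x,y)\mapsto\frac{(x,y)}{1-(1-1/N')y}.$$
It preserves segments and is $(2N)^{O(1)}$-bi-Lipschitz on the triangle. On the part where $y\le1-1/\mathrm{poly}$ it is poly-bi-Lipschitz, independently of $N$. That part contains every occupied face. ∎

**Lemma 14.** *Suppose an occupied triangle is drawn with all angles at least $1/Q$, with $Q$ as in Lemma 13. Then it has a nicely drawn filling whose occupied faces have margin at least $\mu/10$.*

*Proof.* Let $ab$ be a longest side and $z_0$ the opposite corner. Apply a similarity and a shear of distortion at most $2$, so that $z_0=(0,-1)$, $a=(-\lambda,0)$ and $b=(\lambda',0)$, where $1/2\le\lambda,\lambda'\le\mathrm{poly}$.

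While $z_{i-1}ab$ is occupied, let $H_i$ be its piece, with $v_S=z_{i-1}$, and let $z_i$ be its top vertex. This stops after $k\le d$ steps. Take the inner vertices of $H_i$ as drawn in Proposition 11(B). Scale them by $\eta=\mu/(100d)$, and translate them by $(0,-(k+1-i)\eta)$.

From this cluster, the directions to $a$, $b$ and $z_{i-1}$ are within $\mu/40$ of left, right and down. So every face of $H_i$ with at most one outer vertex keeps margin at least $\mu/2$. The faces on $z_{i-1}a$ and $z_{i-1}b$ are positively oriented and have an almost right angle. The one remaining face of the filling is $z_kab$. It is unoccupied and has height $\asymp\eta$.

At a vertex with an edge leaving its cluster, all edges have lengths between $1/\mathrm{poly}$ and poly. Hence the drawing is nice. Undo the shear and the similarity. ∎

*Proof of Theorem 2.* Draw the outer triangle of $G$ as an equilateral triangle. Fill the occupied faces in generations, using Lemma 13 and Lemma 14 alternately.

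The occupied faces produced by each lemma satisfy the hypothesis of the other. Those produced by Lemma 14 have poly side ratio. So all fillings are nice, with one polynomial bound for all generations. In particular, all final angles are at least $1/\mathrm{poly}$.

After an application of Lemma 13, the corners of the filled triangle lie in no occupied face inside it. So each vertex takes part in at most three consecutive generations. A filling with corner $q$ shares an edge at $q$ with its parent filling. Therefore any two edges at $q$ have poly length ratio. ∎

This completes the proof of Theorem 1. The optimal exponents remain open. For angular resolution the exponent is at least $3/2$ by [6]. For slopes we do not know a superlinear lower bound.
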